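\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{problem}[thm]{Problem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\one}{\mathbf 1}
\newcommand{\Dim}{\mathcal S}

\title{Tight Isoperimetric and Distortion Bounds for Tubular Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Dehn function, distortion, tubular group, isoperimetric spectrum}

\begin{document}

\begin{abstract}
We study the following problem: given a tubular group, find its Dehn function and
the growth of the powers of each of its elements. Exact answers were known for
particular families, notably the snowflake groups, and in general it was known
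that the Dehn function is quadratic exactly when no element is distorted. We solve
the problem for all tubular groups, also when the vertex groups have rank greater
than two. The Dehn function is always either exponential or equivalent to a power
$n^\alpha$. The case is decidable, $\alpha$ is computable, and we determine which
exponents occur. For every nontrivial element $g$, the word length of $g^N$ has
order $N^s(\log N)^k$, and we determine which pairs $(s,k)$ occur. The proof first
reduces the word metric to a finite system of univariate recurrences with choice.
It then solves this system, and finally converts bounds on length into bounds on
area.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{Dehn function} of a finitely presented group gives the number of
applications of relations needed, in the worst case, to prove that a word of
length $n$ is trivial. It is closely connected with \emph{distortion}: if a large
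power $g^N$ can be written as a short word, then short words may take many steps
to cancel.

A group is \emph{tubular} if it is the fundamental group of a finite graph of
groups with vertex groups $\Z^2$ and edge groups $\Z$. Brady and Bridson~\cite{BB}
used such groups, the snowflake groups, to prove that the exponents of Dehn
functions are dense in $[2,\infty)$. A larger family was analyzed in~\cite{BBFS}.
These groups are designed so that one can identify the most efficient way to
shorten a word. For an arbitrary tubular group, Munro and Petyt~\cite{MP} proved
that the Dehn function is super-quadratic if and only if some element is
distorted. This leaves open which functions can arise and how to find the one
belonging to a given group. We answer both questions.

Two examples show what a general answer must cover. In
\[
 G_1=\langle a,b,t_1,t_2\mid [a,b]=1,\ t_1a^2t_1^{-1}=ab,\ t_2b^3t_2^{-1}=ab\rangle
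\]
we can split $(ab)^N$ as $a^Nb^N$ and conjugate the factors to $(ab)^{N/2}$ and
$(ab)^{N/3}$. Repeating this gives a word of length $O(N^s)$, where
$2^{-s}+3^{-s}=1$. We shall see that this is optimal, and that the Dehn function
is $n^{2/s}$, with $2/s\approx2.538$. In
\[
 G_2=\langle a,b,t_1,t_2\mid [a,b]=1,\ t_1a^2t_1^{-1}=ab,\ t_2b^2t_2^{-1}=b\rangle
\]
the element $b^N$ has length of order $\log N$. We can halve the exponent of $a$
at the price of one power of $b$. These costs accumulate, and $a^N$ has length of
order $(\log N)^2$. Thus $\langle a\rangle$ has distortion $e^{\sqrt n}$.

In general, many shortening strategies compete, and an optimal one may increase
an exponent before reducing it. We show that a word can do no better, up to a
constant factor, than the best of finitely many explicit strategies.

\section{Preliminaries}

\subsection{Notations}

We write $f\asymp g$ if $f(N)/g(N)$ lies between two positive constants for all
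large $N$. The letters $C,c$ denote positive constants that depend only on the
group or recurrence under discussion and may change between occurrences. We use
$\|x\|$ for the $\ell^1$-norm, $\rho(M)$ for the spectral radius, and $|\cdot|$ for
the length of a path or the word length of a group element.

The area of a null-homotopic edge loop in a $2$-complex is the least number of
$2$-cells in a van Kampen diagram for it. The Dehn function $\delta_G(n)$ is the
largest area of such a loop of length at most $n$, in a fixed finite complex with
fundamental group $G$. We write $f\preccurlyeq g$ if $f(n)\le Cg(Cn+C)+Cn+C$, and
$f\simeq g$ if this holds in both directions. The $\simeq$-class of $\delta_G$
depends only on $G$.

\subsection{Tubular groups}

We allow higher rank throughout. The input is a finite connected graph, with a
group $A_v=\Z^{r_v}$, $r_v\ge2$, at each vertex $v$. Each end $p$ of an edge lies
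at a vertex $v(p)$ and carries a nonzero vector $u_p\in A_{v(p)}$. The other end
of that edge is $\bar p$. We write $G$ for the fundamental group of this graph of
groups, in which $u_p$ is conjugate to $u_{\bar p}$, and call $G$ tubular.

\begin{defi}
The \emph{ports} at $v$ are the edge ends at $v$, the standard basis vectors of
$A_v$, and any finite set of further nonzero vectors of $A_v$ that we wish to
study. The vector of a port $p$ is $u_p$ and its vertex is $v(p)$. Distinct ports
may have equal or parallel vectors.
\end{defi}

\subsection{The geometry, more formally}

Let $K$ be the following finite $2$-complex, whose fundamental group is $G$. It
has a $0$-cell for each vertex and a loop $a_p$ at $v(p)$ for each port $p$. Each
edge $\{p,\bar p\}$ gives a $1$-cell $t_p=t_{\bar p}^{-1}$ from $v(p)$ to
$v(\bar p)$. The \emph{flat cells} say that the basis loops at a vertex commute,
and equate every other $a_p$ with a word in the basis loops representing $u_p$.
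The \emph{tube cells}, one for each edge, say that $a_p=t_pa_{\bar p}t_p^{-1}$.

We use the standard description of the universal cover $X$ of $K$ as a tree of
spaces~\cite{SW}. The lifts of the $a_p$ and of the flat cells form disjoint
\emph{sheets}. Once an origin is chosen, the vertex set of a sheet over $v$ is
$A_v$. The tube cells form \emph{strips}, each joining a line $x+\Z u_p$ in one
sheet to a line $x'+\Z u_{\bar p}$ in another. Sheets and strips are the vertices
and edges of the Bass--Serre tree.

A \emph{$v$-word} is an edge loop $w$ at $v$ whose lifts begin and end in the same
sheet. Its \emph{value} $[w]\in A_v$ is the difference of the endpoints. For
$x\in A_v$, let $\ell(x)$ be the least length of a $v$-word of value $x$. Up to
constant factors this is the word length of $x$ in $G$. For real $N\ge0$ put
\[
 L_p(N)=\max\{\ell(ju_p): j\in\Z,\ |j|\le N\}.
\]
The following form of Britton's lemma allows us to argue by induction on words.

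\begin{lem}\label{lem:britton}
Every nonempty $v$-word $w$ has one of these forms:
\begin{enumerate}
\item $a_p^{\pm1}$;
\item $w_1w_2$, where $w_1,w_2$ are nonempty $v$-words;
\item $t_pw't_p^{-1}$, where $w'$ is a $v(\bar p)$-word, $[w']=Nu_{\bar p}$ and
$[w]=Nu_p$ for some $N\in\Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Lift $w$. If it revisits its first sheet before the end, we have (2). Otherwise it
is one edge of that sheet, or it leaves through a strip and returns only at its
last step. As the sheets form a tree, it returns through the same strip, which
gives (3).
\end{proof}

\section{The Problems and the Results}

We consider two problems for a tubular group $G$.

\begin{problem}
\emph{Distortion problem}: given $g\in G\setminus\{1\}$, find the order of growth
of $|g^N|$.
\end{problem}

\begin{problem}
\emph{Isoperimetric problem}: find $\delta_G$ up to $\simeq$.
\end{problem}

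Say that $g$ has \emph{type} $(s,k)$ if $|g^N|\asymp N^s(\log N)^k$. The
distortion function of $\langle g\rangle$ is then equivalent to
$(n/(\log n)^k)^{1/s}$ if $s>0$, and to $\exp(n^{1/k})$ if $s=0$.

\begin{thm}\label{thm:type}
Every nontrivial element of $G$ has a type $(s,k)$, with $0\le s\le1$ and $k$ a
nonnegative integer.
\end{thm}

\begin{thm}\label{thm:dehn}
The exponent $s$ attains a minimum $\sigma$ over $G\setminus\{1\}$, and
\[
 \delta_G(n)\simeq
 \begin{cases} n^{2/\sigma}&\text{if }\sigma>0,\\ 2^n&\text{if }\sigma=0.\end{cases}
\]
Moreover, $\sigma=0$ if and only if some $g\ne1$ has conjugate powers $g^i,g^j$
with $|i|\ne|j|$.
\end{thm}

To describe the exponents, take a finite strongly connected directed multigraph
whose arcs are labelled by rationals $\lambda\in(0,1)$. Let $M(z)_{pq}$ be the sum
of $\lambda^z$ over the arcs from $p$ to $q$. Let $\Dim$ be the set of all
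$s\in(0,1)$ that satisfy $\rho(M(s))=1$ for some such graph. These are the
Mauldin--Williams dimensions~\cite{MW} in $(0,1)$ with rational ratios.

\begin{thm}\label{thm:realize}
The types of elements of tubular groups are exactly
\[
 (1,0),\qquad (s,k)\text{ with }s\in\Dim,\ k\ge0,\qquad (0,k)\text{ with }k\ge1.
\]
The Dehn functions of tubular groups are exactly $n^2$, $n^{2/s}$ with $s\in\Dim$,
and $2^n$. All of these occur with every vertex group of rank two.
\end{thm}

The rest of the paper proceeds as follows.
\begin{itemize}
\item Section~\ref{sec:rules} reduces the word metric to a system of recurrences.
\item Section~\ref{sec:solve} solves the system and proves Theorem~\ref{thm:type}.
\item Sections~\ref{sec:dehn} and~\ref{sec:realize} prove Theorems~\ref{thm:dehn}
and~\ref{thm:realize}.
\item Section~\ref{sec:compute} shows how to compute $\sigma$ to any precision,
and how to decide whether $\delta_G$ is quadratic and whether it is exponential.
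\end{itemize}

\section{Proof Ideas}

\subsection{From many variables to one}
A word of value $Nu_p$ expresses that vector as a combination of all the port
vectors, and there are infinitely many such combinations. The cost of travelling
in one direction, however, should be a concave function of the distance. A concave
function on a polyhedron is minimized at a vertex. Only finitely many combinations
remain, and each gives a recurrence in the single variable $N$.

\subsection{Removing the choice}
A geodesic may use different recurrences at different scales. We transform the
system into a dynamic program with a parameter $z$, for which one fixed choice per
port is optimal. The first pole of the optimal value, as $z$ decreases, gives $s$,
and its order gives $k$. The residues at that pole satisfy \emph{all} the
recurrence inequalities, with no multiplicative loss. This matters because they
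are applied recursively, to unbounded depth.

\subsection{From length to area}
We show that a least exponent $\sigma>0$ is attained, without a logarithmic
factor, in two independent directions of one sheet. These span a large
parallelogram with a short boundary. This is why logarithms occur in
Theorem~\ref{thm:type} and not in Theorem~\ref{thm:dehn}.

\section{The Recurrences}\label{sec:rules}

\begin{defi}
A \emph{rule} is a nonempty finite list of \emph{terms}
$(q_1,\lambda_1),\dots,(q_m,\lambda_m)$, where the \emph{ratios} $\lambda_i$ are
positive rationals. A port $p$ has the following finitely many rules.
\begin{itemize}
\item \emph{Crossing}: $(\bar p,1)$, if $p$ is an edge end.
\item \emph{Splitting}: $(q_1,|c_1|),\dots,(q_m,|c_m|)$, whenever
$q_1,\dots,q_m\ne p$ are ports at $v(p)$ with linearly independent vectors and
$u_p=\sum_ic_iu_{q_i}$ with all $c_i\ne0$. We allow $m=1$.
\item \emph{Halving}: $(p,\frac12),(p,\frac12)$.
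\end{itemize}
\end{defi}

\subsection{Soundness}

\begin{lem}\label{lem:sound}
For every rule of $p$ and all $N\ge0$, we have
$L_p(N)\le C+\sum_iL_{q_i}(\lambda_iN)$.
\end{lem}

\begin{proof}
For crossing, conjugate by $t_p$. The other rules come from an identity
$u_p=\sum_ic_iu_{q_i}$ with $\lambda_i=|c_i|$. Let $d$ be a common denominator of
the $c_i$. Given $|j|\le N$, write $j=j'+r$ with $d\mid j'$, $|j'|\le|j|$ and
$|r|<d$. Then $ju_p=ru_p+\sum_i(c_ij')u_{q_i}$, with integer coefficients.
\end{proof}

\subsection{Completeness}

A \emph{gauge} is a continuous, concave, nondecreasing function
$F:[0,\infty)\to[0,\infty)$ with $F(0)=0$. Gauges are subadditive. A family of
gauges $(F_p)$, one per port, is \emph{admissible} if there is $C_0$ such that
\begin{equation}\label{eq:adm}
 F_p(N)\le C_0+\sum_iF_{q_i}(\lambda_iN)\qquad(N\ge0)
\end{equation}
for every crossing or splitting rule of every port $p$. It suffices to
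check~\eqref{eq:adm} for large $N$. For $x\in A_v$ define
\[
 \Phi(x)=\inf\Bigl\{\sum_pF_p(|\tau_p|)\ :\ x=\sum_p\tau_pu_p,\ \tau_p\in\mathbb R\Bigr\},
\]
where $p$ ranges over the ports at $v$.

\begin{lem}\label{lem:vertex}
The infimum is attained by some $\tau$ for which the vectors $u_p$ with
$\tau_p\ne0$ are linearly independent.
\end{lem}

\begin{proof}
Suppose the support of $\tau$ carries a nontrivial relation $\sum_p\kappa_pu_p=0$.
Let $I$ be the largest closed interval containing $0$ on which no coordinate of
$\tau+\theta\kappa$ changes sign. It has at least one finite endpoint. On $I$ the
cost is a nonnegative concave function of $\theta$, so it is minimized at a finite
endpoint. There the support is smaller. By repeating this step we reach an
independent support without increasing the cost. There are only finitely many
representations of $x$ with independent support.
\end{proof}

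\begin{lem}\label{lem:complete}
If $(F_p)$ is admissible, then $\Phi(x)\le C\ell(x)$ for all $x\in A_v$, and
$F_p(|N|)\le C_0+C\ell(Nu_p)$ for all ports $p$ and all $N\in\Z$.
\end{lem}

\begin{proof}
For $N\ne0$, a representation of $Nu_p$ with independent support either uses $p$
alone or is a multiple of a splitting rule of $p$. Lemma~\ref{lem:vertex}
and~\eqref{eq:adm} therefore give
\begin{equation}\label{eq:phi}
 \Phi(Nu_p)\le F_p(|N|)\le\Phi(Nu_p)+C_0 .
\end{equation}
Let $C$ be at least $C_0$ and every $F_p(1)$. We prove $\Phi([w])\le C|w|$ by
induction, using Lemma~\ref{lem:britton}. The empty word and case (1) are
immediate. Case (2) follows because $\Phi$ is subadditive. In case (3),
\[
 \Phi(Nu_p)\le F_p(|N|)\le F_{\bar p}(|N|)+C_0\le\Phi(Nu_{\bar p})+2C_0
 \le C|w'|+2C_0\le C|w|.
\]
This proves the first assertion, and~\eqref{eq:phi} gives the second.
\end{proof}

\begin{exa}
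In $G_2$, written additively, the ports lie on the lines through $a$, $b$ and
$a+b$. For large $N$ put $f(2Na)=f(N(a+b))=(\log_2N)^2$ and $f(Nb)=2\log_2N$. Take
gauges with $F_p(N)=f(Nu_p)$ for large $N$. Each of $f(Na)$, $f(Nb)$, $f(N(a+b))$
is at most the sum of the other two, and crossing an edge changes $f$ by at most
$2$. So the family is admissible, and $a$ has type $(0,2)$ as claimed in the
introduction.
\end{exa}

\section{Solving the Recurrences}\label{sec:solve}

\subsection{Recurrences without choice}

A \emph{scheme} is a finite set $Q$ with one rule for each element, all terms
referring to elements of $Q$. We view the terms as labelled arcs. Let $M(z)_{pq}$
be the sum of $\lambda^z$ over the terms $(q,\lambda)$ in the rule of $p$.

Unfolding the rules from $p$ gives an infinite rooted tree. The \emph{weight} of a
node is the product of the ratios on the path from the root. For $z\ge0$ let
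\[
 H_p(z)=\sum_{\text{nodes}}(\text{weight})^z=\sum_{j\ge0}\bigl(M(z)^j\one\bigr)_p
 \in[1,\infty].
\]
Then
\begin{equation}\label{eq:H}
 H_p(z)=1+\sum_i\lambda_i^zH_{q_i}(z).
\end{equation}
Call $p$ \emph{convergent} if $H_p(z)<\infty$ for some $z$, and let $s_p$ be the
infimum of such $z$. In this case only finitely many nodes have weight above any
given positive number. Also, every $q$ reachable from $p$ is convergent, with
$s_q\le s_p$.

\begin{lem}\label{lem:pole}
Let $p$ be convergent. Then $H_p(z)<\infty$ exactly for $z>s_p$. On this interval
$H_p$ agrees with a meromorphic function on $\mathbb C$ that has a pole at $s_p$.
The restriction of $M(s_p)$ to the elements reachable from $p$ has spectral
radius $1$.
\end{lem}

\begin{proof}
Restrict to the elements reachable from $p$. If $H_p(z)$ is finite then so is
every $H_q(z)$. Hence finiteness is equivalent to $\rho(M(z))<1$, and then
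$H(z)=(I-M(z))^{-1}\one$, which is meromorphic by Cramer's rule. The set of such
$z$ is open in $[0,\infty)$. It omits $0$ because the tree is infinite, and it is
upward closed because only finitely many weights exceed $1$. So it equals
$(s_p,\infty)$, and $\rho(M(s_p))=1$ by continuity. By Fatou's lemma,
$H_p(z)\to\infty$ as $z\downarrow s_p$.
\end{proof}

We also write $H_p$ for the meromorphic continuation. Let $k_p+1$ be the order of
the pole of $H_p(z)/z$ at $s_p$, and call $(s_p,k_p)$ the \emph{type of $p$ in the
scheme}. Note that $k_p\ge1$ if $s_p=0$.

We use the following computation twice. If $h(z)=c(z-s)^{-k-1}+\cdots$ has a pole
of order $k+1$ at $s$, then
\begin{equation}\label{eq:res}
 \Res_{z=s}h(z)N^z=N^s\Bigl(\frac{c}{k!}(\log N)^k+\text{lower powers of }\log N\Bigr).
\end{equation}
If $h$ is real on the real axis and nonnegative along a sequence
$z_j\downarrow s$, then $c>0$.

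For $s\ge s_q$ define
\[
 R_q^s(N)=\Res_{z=s}\frac{H_q(z)N^z}{z}.
\]
This is $0$ if $s>s_q$. If $s=s_q$, it has the form~\eqref{eq:res} with $k=k_q$
and $c>0$. Taking residues in~\eqref{eq:H} gives, for the rule of $q$,
\begin{equation}\label{eq:R}
 R_q^s(N)=\varepsilon_s+\sum_iR_{q_i}^s(\lambda_iN),
\end{equation}
where $\varepsilon_0=1$ and $\varepsilon_s=0$ for $s>0$.

\begin{lem}\label{lem:upper}
Suppose that nondecreasing functions $L_q:[0,\infty)\to[0,\infty)$ satisfy
$L_q(N)\le C+\sum_iL_{q_i}(\lambda_iN)$ for the rules of a scheme. If $p$ is
convergent, then $L_p(N)=O(N^{s_p}(\log N)^{k_p})$.
\end{lem}

\begin{proof}
Restrict to the elements reachable from $p$ and let $s=s_p$. If $s=0$, put
$U_q=R_q^0$. If $s>0$, choose $y\in(0,s)$ that exceeds every $s_q<s$ and is not a
pole of any $H_q$. Using the meromorphic continuations, put
\[
 U_q(N)=R_q^s(N)+H_q(y)N^y .
\]
In both cases~\eqref{eq:H} and~\eqref{eq:R} give
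\[
 U_q(N)\ge1+\sum_iU_{q_i}(\lambda_iN)\qquad(N\ge1).
\]
Every $U_q$ tends to infinity: if $s_q=s$ the residue dominates, and if $s_q<s$
then $H_q(y)\ge1$.

Let $\lambda\le1$ be a positive lower bound for the ratios. Choose $N_0\ge1$ such
that all $U_q\ge1$ on $[\lambda N_0,\infty)$. For $N\ge N_0$, give each node the
argument $N\cdot\text{weight}$, and unfold from $p$, stopping at nodes whose
argument is below $N_0$. The resulting tree is finite, and its leaves have
arguments in $[\lambda N_0,N_0)$. The last displayed inequality shows that it has
at most $U_p(N)$ nodes. Hence $L_p(N)\le(C+\max_qL_q(N_0))\,U_p(N)$.
\end{proof}

\begin{lem}\label{lem:gauge}
If $s_q<1$ or $(s_q,k_q)=(1,0)$, then some gauge agrees with $R_q^{s_q}$ for all
large $N$.
\end{lem}

\begin{proof}
Write $R=R_q^{s_q}$. For type $(1,0)$ we have $R(N)=cN$. Otherwise,
differentiating~\eqref{eq:res} shows that $R$ is eventually positive, increasing
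and concave, and that $NR'(N)/R(N)\to s_q<1$. For large $N_1$, replace $R$ on
$[0,N_1]$ by the chord from the origin to $(N_1,R(N_1))$.
\end{proof}

\subsection{Handling choice}

A \emph{policy} $\pi$ selects one rule for each port of $G$. It is a scheme, and
we mark its associated quantities with a superscript $\pi$. There are finitely
many policies. The next lemma is the classical optimality of stationary
policies~\cite{Str}, whose proof in our setting is short.

\begin{lem}\label{lem:bellman}
For each $z\ge0$, some policy $\pi$ minimizes $H_p^\pi(z)$ for all ports $p$
simultaneously. For this policy and every rule of $p$,
\[
 H_p^\pi(z)\le1+\sum_i\lambda_i^zH_{q_i}^\pi(z).
\]
\end{lem}

\begin{proof}
Let $B(h)_p$ be the minimum of $1+\sum_i\lambda_i^zh_{q_i}$ over the rules of $p$.
The vectors $B^j(0)$ increase to a limit $h$, possibly with infinite entries. As
there are finitely many rules, $B(h)=h$. By induction $B^j(0)\le H^{\pi'}(z)$ for
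every policy $\pi'$, so $h\le H^{\pi'}(z)$. Let $\pi$ select rules attaining the
minima in $B(h)$. Then $h=\one+M^\pi(z)h$, and iterating gives $h\ge H^\pi(z)$.
Thus $H^\pi(z)=h=B(h)$.
\end{proof}

For a port $p$, define $(s_p,k_p)$ as the lexicographically least type
$(s_p^\pi,k_p^\pi)$ over the policies in which $p$ is convergent. The policy that
always halves has $H_p(z)=1/(1-2^{1-z})$. So the minimum exists and is at most
$(1,0)$.

\begin{lem}\label{lem:main}
There is an admissible family with $F_p(N)\asymp N^{s_p}(\log N)^{k_p}$ for all
ports $p$. If $s_p=1$, then $F_p$ is linear.
\end{lem}

\begin{proof}
For each value $s$ taken by the $s_p$, choose a sequence $z_j\downarrow s$ along
which Lemma~\ref{lem:bellman} yields one and the same policy $\pi$. If $s_q\le s$,
then $H_q^\pi(z_j)<\infty$ for all $j$, so $s_q^\pi\le s$. Define $R_q^s$ using
this policy. Optimality has two consequences.
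\begin{itemize}
\item If $s_q<s$, then $H_q^\pi(z_j)$ is bounded in $j$, so $R_q^s=0$.
\item If $s_q=s$, then the pole of $H_q^\pi$ at $s$ has the least possible order,
so $(s_q^\pi,k_q^\pi)=(s_q,k_q)$.
\end{itemize}
Let $F_q$ be a gauge that eventually equals $R_q^{s_q}$, as in
Lemma~\ref{lem:gauge}.

We check~\eqref{eq:adm} for large $N$. Fix any rule of $p$, and let $s=s_p$. If
some $s_{q_i}>s$, then $F_{q_i}(\lambda_iN)$ alone eventually exceeds $F_p(N)$.
Otherwise, with $\pi$ and $z_j$ as chosen for $s$, the meromorphic function
\[
 h(z)=\frac1z\Bigl(1+\sum_i\lambda_i^zH_{q_i}^\pi(z)-H_p^\pi(z)\Bigr)
\]
is nonnegative at every $z_j$ by Lemma~\ref{lem:bellman}. By~\eqref{eq:res}, the
residue of $h(z)N^z$ at $s$ is zero or eventually positive. Thus, for large $N$,
\[
 F_p(N)=R_p^s(N)\le\varepsilon_s+\sum_iR_{q_i}^s(\lambda_iN)
 \le1+\sum_iF_{q_i}(\lambda_iN).
\]
The last step holds because each $R_{q_i}^s$ is zero or eventually equals
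$F_{q_i}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:type}]
If $g$ fixes no vertex of the Bass--Serre tree, it translates along an axis, so
$|g^N|\asymp N$. Otherwise $g$ is conjugate to a nonzero vector of some $A_v$,
which we include as a port $p$. Lemmas~\ref{lem:sound} and~\ref{lem:upper},
applied to a policy that attains $(s_p,k_p)$, give
$\ell(Nu_p)=O(N^{s_p}(\log N)^{k_p})$. Lemmas~\ref{lem:main}
and~\ref{lem:complete} give the matching lower bound.
\end{proof}

\subsection{Strongly connected schemes}

\begin{lem}\label{lem:irred}
Let a scheme be strongly connected, with convergent elements, and let $s$ be their
common exponent.
\begin{enumerate}
\item The ratios can be replaced by rationals in $(0,1)$ without changing the
function $\rho(M(z))$.
\item Every $H_q$ has a simple pole at $s$. So every element has type $(s,0)$ if
$s>0$, and $(0,1)$ if $s=0$.
\item We have $s=0$ if and only if every rule has one term.
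\end{enumerate}
\end{lem}

\begin{proof}
(1) By convergence, the product of the ratios around any cycle is less than $1$.
This remains true if every ratio is multiplied by a suitable rational $\eta>1$.
Let $d_q$ be the largest product of these enlarged ratios along a path starting at
$q$, the empty path included. It is attained on a simple path, so it is rational.
Replace each term $(q',\lambda)$ in the rule of $q$ by $(q',\lambda d_{q'}/d_q)$.
The new ratios are at most $1/\eta$. The matrix $M(z)$ is conjugated by a diagonal
matrix, and the weights of nodes change by bounded factors.

(2) By the proof of (1), we may assume that the ratios lie in
$[\lambda,\lambda']\subset(0,1)$. Let $\xi>0$ be a Perron vector, so that
$M(s)\xi=\xi$. For $z>s$ we have
$\lambda^{z-s}\xi\le M(z)\xi\le(\lambda')^{z-s}\xi$. Summing geometric series
shows that $H_q(z)$ has order $1/(z-s)$ as $z\downarrow s$.

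(3) After (1), $\rho(M(z))$ is strictly decreasing, so $s=0$ exactly when
$\rho(M(0))=1$. The row sums of the irreducible matrix $M(0)$ are the numbers of
terms in the rules. Its spectral radius is $1$ exactly when they all equal $1$.
\end{proof}

\section{The Dehn Function}\label{sec:dehn}

Let $\sigma$ be the least $s_p$ over the ports.

\begin{lem}\label{lem:norm}
For all $x\in A_v$ we have $\|x\|\le C^{\ell(x)}$. If $\sigma>0$, then
$\|x\|\le C\ell(x)^{1/\sigma}$.
\end{lem}

\begin{proof}
Use the gauges of Lemma~\ref{lem:main}. Every representation of $x$ has a
coefficient with $|\tau_p|\ge c\|x\|$. By Lemma~\ref{lem:complete},
$\min_pF_p(c\|x\|)\le C\ell(x)$. For large $N$, each $F_p(N)$ is at least
$c\log N$ and at least $cN^\sigma$.
\end{proof}

In particular, $\sigma$ is the least exponent of any nontrivial element of $G$.

\subsection{The upper bound}

For $x\in A_v$, fix a shortest path $\gamma_x$ of basis edges from $0$ to $x$ that
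stays uniformly close to the straight segment. One is obtained by rounding the
coordinates of $\theta x$ toward zero as $\theta$ runs from $0$ to $1$.

\begin{lem}\label{lem:flat}
We have $\Area(\gamma_x\gamma_y\gamma_{x+y}^{-1})\le C\|x\|\,\|y\|$ and
$\Area(a_p^N\gamma_{Nu_p}^{-1})\le C|N|$.
\end{lem}

\begin{proof}
Take two paths of basis edges with common endpoints and total length $n$. Suppose
they can be traversed, with pauses, while staying within distance $d\ge1$ of each
other. Join simultaneous positions by paths that adjust the coordinates in a fixed
order. One step at either end changes the joining path by $O(d)$ commutations. So
the two paths bound area $O(dn)$.

The first claim is trivial if $x=0$ or $y=0$. Otherwise it follows with
$d=O(\min(\|x\|,\|y\|))$ and $n=O(\max(\|x\|,\|y\|))$. For the second, replace each
$a_p$ by its word in the basis, using at most $|N|$ cells, and take $d=O(1)$.
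\end{proof}

For a $v$-word $w$ let $A(w)=\Area(w\gamma_{[w]}^{-1})$. A null-homotopic loop at
$v$ is a $v$-word of value $0$, and for it $A(w)=\Area(w)$. In the three cases of
Lemma~\ref{lem:britton}, Lemma~\ref{lem:flat} gives
\[
 A(w)\le C,\qquad
 A(w)\le A(w_1)+A(w_2)+C\|[w_1]\|\,\|[w_2]\|,\qquad
 A(w)\le A(w')+C\|[w]\|.
\]
In the third case we change $w'$ to $\gamma_{[w']}$ and then to $a_{\bar p}^N$,
cross $|N|$ tube cells, and change $a_p^N$ to $\gamma_{[w]}$.

A word of length $n$ is decomposed in $O(n)$ steps. By Lemma~\ref{lem:norm} each
costs at most $C^n$, so $\delta_G\preccurlyeq2^n$.

Now let $\sigma>0$ and $\beta=1/\sigma\ge1$. We show by induction that
$A(w)\le Dn^{2\beta}$, where $n=|w|$ and $D$ is a sufficiently large constant. In
case (2), with $n_i=|w_i|$,
\[
 A(w)\le D(n_1^{2\beta}+n_2^{2\beta})+C(n_1n_2)^\beta
 \le D(n_1^\beta+n_2^\beta)^2\le Dn^{2\beta}.
\]
In case (3), $A(w)\le D(n-2)^{2\beta}+Cn^\beta\le Dn^{2\beta}$, because
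$n^{2\beta}-(n-2)^{2\beta}\ge2n^{2\beta-1}\ge2n^\beta$. Hence
$\delta_G\preccurlyeq n^{2/\sigma}$.

\subsection{The most distorted directions}

\begin{lem}\label{lem:bottom}
If $\sigma>0$, some vertex has ports $q,q'$ with linearly independent vectors and
$L_q(N),L_{q'}(N)=O(N^\sigma)$. If $\sigma=0$, there is a cycle of one-term rules
whose ratios have product less than $1$, and $L_q(N)=O(\log N)$ for the ports $q$
on it.
\end{lem}

\begin{proof}
If $\sigma=1$, take two basis vectors. Suppose $\sigma<1$, and choose $p$ and
$\pi$ with $s_p^\pi=\sigma$. Among the ports reachable from $p$ under $\pi$, choose
a strongly connected component $Q$ that no arc leaves. For $q\in Q$ we have
$\sigma\le s_q^\pi\le s_p^\pi=\sigma$. So Lemma~\ref{lem:irred} applies to $Q$ with
$s=\sigma$, and Lemma~\ref{lem:upper} gives the stated bound on $L_q$ for every
$q\in Q$.

If $\sigma=0$, then $Q$ is the required cycle. If $\sigma>0$, some rule of $Q$ has
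at least two terms. It is not a halving rule, since then $Q$ would be a single
port with exponent $1$. So it is a splitting rule, and two of its terms give $q$
and $q'$.
\end{proof}

This also proves the last assertion of Theorem~\ref{thm:dehn}. A cycle of one-term
rules through $q$ with product $\mu\ne1$ shows that $ju_q$ is conjugate to
$\pm\mu ju_q$ for a suitable integer $j>0$. Conversely, let $g\ne1$ have conjugate
powers $g^i,g^j$ with $|i|<|j|$. For every $N$ there is $N'$ with
$|N'|\le|i/j|\,|N|$ and $|g^N|\le C+|g^{N'}|$. So $|g^N|=O(\log N)$, and
$\sigma=0$.

\subsection{The lower bounds}

Let $\theta$ be a $1$-cochain on $X$ whose value on the boundary of every $2$-cell
is at most $C$ in absolute value. Then every loop $w$ in $X$ satisfies
$\Area(w)\ge|\theta(w)|/C$.

Fix a sheet $S$ with vertex set $A_v$. A \emph{branch} is a component of
$X\setminus S$. Each branch is attached to $S$ along one line $x_0+\Z u_p$. A path
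with endpoints in $S$ consists of edges of $S$ and \emph{excursions} into
branches, and both endpoints of an excursion lie on the attaching line.

\medskip\noindent\textbf{The case $\sigma>0$.}
Take $q,q'$ from Lemma~\ref{lem:bottom}, and a sheet $S$ over their vertex. Choose
an alternating bilinear form $\omega$ on $A_v$ with $\omega(u_q,u_{q'})\ne0$. For
an edge of $S$ from $x$ to $x'$, let $\theta=\omega(x,x')$. For a branch $B$
attached along $x_0+\Z u_p$, put
\[
 f_B(x_0+iu_p)=i\,\omega(x_0,u_p),\qquad f_B=0\text{ at the vertices of }B.
\]
On each edge of $B$, including those with an endpoint in $S$, let $\theta$ be the
increment of $f_B$.

For $x,x'$ on the attaching line we have $f_B(x')-f_B(x)=\omega(x,x')$. Hence
$\theta$ vanishes on the boundary of every $2$-cell outside $S$, and an excursion
from $x$ to $x'$ contributes $\omega(x,x')$. It follows that $\theta$ takes the
value $\theta_0(w)+\omega(x,[w])$ on the lift of a $v$-word $w$ starting at $x$,
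where $\theta_0(w)$ does not depend on $x$. In particular, $\theta$ is bounded on
the boundaries of the cells of $S$.

Let $w,w'$ be shortest $v$-words with values $x=Nu_q$ and $y=Nu_{q'}$. The
commutator $ww'w^{-1}w'^{-1}$ lifts to a loop of length $O(N^\sigma)$. The value of
$\theta$ on it is
\[
 \omega(x,y)-\omega(y,x)=2N^2\omega(u_q,u_{q'}).
\]
Therefore $\delta_G\succcurlyeq n^{2/\sigma}$.

\medskip\noindent\textbf{The case $\sigma=0$.}
Take $q$ from Lemma~\ref{lem:bottom}. Let $w$ have value $Nu_q$ and length
$n=O(\log N)$, and lift it from the origin of a sheet $S$. For a branch $B$
attached in direction $u_p$, let $d(B)u_p$ be the sum of the displacements of the
excursions of $w$ into $B$. At most $n$ branches are visited, and the edges of $w$
in $S$ contribute a displacement of size $O(n)$. So, for large $N$, some branch
has $|d(B)|\ge cN/n$.

Choose a basis vector $e$ that is not parallel to the attaching line of $B$. The
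translates $B_j$ of $B$ by $je$ are distinct, and one of $B_1,\dots,B_n$ is not
visited. Hence $|d(B_j)-d(B_{j-1})|\ge cN/n^2$ for some $j$.

Let $B_j$ be attached along $x_0+\Z u_p$. Let $\theta=i$ on the edge from $B_j$ to
$x_0+iu_p$, and $\theta=0$ on all edges not of this form. Then $|\theta|\le1$ on
the boundary of every $2$-cell. The loop $wa_ew^{-1}a_e^{-1}$ traverses $w$
forwards and its translate by $e$ backwards, so $\theta$ takes the value
$d(B_j)-d(B_{j-1})$ on it. This loop has length $O(\log N)$ and area at least
$cN/(\log N)^2$. Therefore $\delta_G\succcurlyeq2^n$, and Theorem~\ref{thm:dehn} is
proved.\qed

\section{Realizing the Bounds}\label{sec:realize}

\begin{lem}\label{lem:realize}
Let $p$ be a convergent element of a scheme, with $s_p<1$. There is a tubular group
with vertex groups $\Z^2$ that has an element of type $(s_p,k_p)$. If the scheme is
strongly connected, this group has $\sigma=s_p$.
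\end{lem}

\begin{proof}
Keep only the elements reachable from $p$. If a rule has more than two terms,
replace all but the first by $(q',1)$, where $q'$ is a new element whose rule
consists of the removed terms. Repeat until all rules have at most two terms. Each
old node of the tree acquires boundedly many new nodes of the same weight, so the
types of the old elements do not change.

Create a vertex group $\Z^2$ for each element $q$, with a \emph{head} vector $h$
and a \emph{tail} vector $b_i$ for each term $(q_i,\lambda_i)$ of its rule:
\[
\begin{array}{ll}
 h=(d,d),\quad b_1=(d/\lambda_1,0),\quad b_2=(0,d/\lambda_2)&\text{for two terms},\\[2pt]
 h=(d,0),\quad b_1=(d/\lambda_1,0)&\text{for one term}.
\end{array}
\]
Here $d$ is a positive integer that makes all entries integral. Thus
$h=\sum_i\lambda_ib_i$. Join $b_i$ by an edge to the head of $q_i$, and include
every head as a port. Splitting and then crossing shows that the functions $L$ of
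the heads satisfy the recurrences of the scheme. So Lemma~\ref{lem:upper} gives
the upper bound.

For the lower bound, let $F_q$ be a gauge that eventually equals $R_q^{s_q}$,
computed in the scheme. By~\eqref{eq:R}, for large $N$,
\[
 F_q(N)=\varepsilon_{s_q}+\sum_{i:\,s_{q_i}=s_q}F_{q_i}(\lambda_iN).
\]
The omitted terms have smaller exponent. Hence, for large $N$,
\begin{equation}\label{eq:triangle}
 \max_iF_{q_i}(\lambda_iN)\le F_q(N)\le1+\sum_iF_{q_i}(\lambda_iN).
\end{equation}
At the vertex $q$, give the head ports the gauge $F_q$ and the $i$th tail the gauge
$F_{q_i}$. Give the $i$th basis vector the gauge $F_{q_i}(\lambda_iN/d)$. In the
one-term case the second basis vector occurs in no splitting rule, and we give it
the gauge $N$.

The two ends of each edge have the same gauge. Splitting rules between parallel
ports satisfy~\eqref{eq:adm} by the choice of gauges or by~\eqref{eq:triangle}.
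Every other splitting rule is a rescaled rearrangement of
$h=\lambda_1b_1+\lambda_2b_2$, and satisfies~\eqref{eq:adm}
by~\eqref{eq:triangle}. So the family is admissible, and Lemma~\ref{lem:complete}
gives the lower bound. If the scheme is strongly connected, every gauge grows at
least as fast as $N^{s_p}$, so $\sigma=s_p$.
\end{proof}

For the scheme with one element $q$ and the rule $(q,\frac12),(q,\frac13)$, this
construction with $d=1$ gives the group $G_1$.

\begin{proof}[Proof of Theorem~\ref{thm:realize}]
We have seen that $s=1$ forces $k=0$ and that $s=0$ forces $k\ge1$. Suppose that
$s=s_p^\pi\in(0,1)$. By Lemma~\ref{lem:pole}, some strongly connected component
reachable from $p$ has a block of $M^\pi(s)$ with spectral radius $1$. The terms
inside this component form a strongly connected scheme with convergent elements.
By Lemma~\ref{lem:irred}(1), $s\in\Dim$. Together with Theorem~\ref{thm:dehn},
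this shows that nothing outside the two lists occurs.

Conversely, let $s\in\Dim\cup\{0\}$, and take a strongly connected scheme $Q$ with
exponent $s$. For $s=0$, use one element $q$ with the rule $(q,\frac12)$.
Lemma~\ref{lem:realize} gives a group with $\sigma=s$, which has the required Dehn
function. By Lemma~\ref{lem:irred}(2), it also gives the least allowed value
of~$k$.

To increase $k$, suppose $p$ has type $(s,k)$ in some scheme. Add a disjoint copy
of $Q$, and append the term $(p,1)$ to the rule of one element $q\in Q$. With $H^Q$
and $M^Q$ denoting the quantities of $Q$ alone, we get
\[
 H_q(z)=H_q^Q(z)+E_{qq}(z)H_p(z),\qquad E(z)=\sum_{j\ge0}M^Q(z)^j .
\]
Appending a fixed path from $q'$ to $q$ shows that $E_{qq}(z)\ge cE_{qq'}(z)$ for
all $q'\in Q$ and all $z>s$ near $s$. Since $H_q^Q=\sum_{q'}E_{qq'}$, the function
$E_{qq}$ also has a simple pole at $s$. So $q$ has type $(s,k+1)$, and
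Lemma~\ref{lem:realize} applies. Finally, $\Z^2$ realizes the type $(1,0)$ and the
Dehn function $n^2$.
\end{proof}

\section{Computability}\label{sec:compute}

\begin{thm}
Given a tubular graph of groups, one can compute $\sigma$, and the exponent $s$ of
any nonzero vector of a vertex group, to any prescribed precision. One can decide
whether $\delta_G$ is exponential and whether it is quadratic. For vertex groups
of bounded rank, both decisions take polynomial time.
\end{thm}

\begin{proof}
Let $z>0$ be rational. By Lemma~\ref{lem:pole}, $s_p<z$ holds exactly when, for
some policy $\pi$, the part of $M^\pi(z)$ reachable from $p$ has spectral radius
less than $1$. The entries are real algebraic numbers, so this is decidable.
Bisection then approximates $s_p$ and $\sigma$.

By Lemma~\ref{lem:bottom} and the paragraph after it, $\sigma=0$ exactly when some
cycle of one-term rules has product different from $1$. One-term rules come in
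mutually inverse pairs, so this can be checked along a spanning forest.

Finally, $\sigma=1$ exactly when the linear system
\[
 h_p\ge1,\qquad h_p\le\sum_i\lambda_ih_{q_i}\quad\text{for all crossing and splitting rules of }p
\]
is feasible. Indeed, a solution gives admissible gauges $h_pN$. Conversely, if
$\sigma=1$, the gauges of Lemma~\ref{lem:main} are linear, and a multiple of their
slopes solves the system. For bounded rank the number of rules is polynomial.
\end{proof}

\section{Related Work}

Brady and Bridson~\cite{BB} showed that the snowflake group $G_{p,q}$ has Dehn
function $n^{2\log_2(2p/q)}$ for $p\ge q$. Brady, Bridson, Forester and
Shankar~\cite{BBFS} constructed groups with Dehn functions $n^{2\log_\lambda r}$,
where $\lambda$ is a Perron--Frobenius eigenvalue and $r$ is a common scaling
factor. Several ingredients of our proof go back to these papers: recursive
shortening of words, the concavity of $N^s$, and the passage from distortion to
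area. Our contribution is to handle arbitrary attaching vectors, for which neither
the best recursion nor the form of its solution is known in advance. The word
metric of snowflake groups is studied further in~\cite{CHW,BR}, and~\cite{GW}
uses these groups to answer questions about one-relator groups.

For arbitrary tubular groups the closest result is that of Munro and
Petyt~\cite{MP}. It follows from Theorems~\ref{thm:type}--\ref{thm:realize}, which
also show that a super-quadratic Dehn function is at least $n^{2+\epsilon}$ for
some $\epsilon>0$. When the vertex groups have rank two, the exponential lower
bound in the presence of a subgroup $BS(i,j)$ with $|i|\ne|j|$ is a case of a
theorem of Gersten~\cite{Ger}. Dehn functions of general graphs of groups are
studied in~\cite{LW}.

The principle behind Lemma~\ref{lem:vertex} is classical in concave programming.
Ben-Amram and Hamilton~\cite{BH} use the vertices of a polyhedron to reduce
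multivariate growth bounds to univariate ones, for loop programs. Reading
asymptotics from poles is the Mellin transform method~\cite{FGD}. Comparing
stationary policies near a critical parameter, through their Laurent expansions,
is due to Blackwell~\cite{Bla} and Veinott~\cite{Vei}. For the related theory of
minima of nonnegative linear maps, see~\cite{Bon}.

\section{Conclusion}

We have determined the Dehn function of every tubular group and the distortion of
every cyclic subgroup, and identified all the functions that occur. Distortion may
involve logarithmic factors or have intermediate growth, while the Dehn function
is always a pure power or exponential.

Some questions remain.
\begin{enumerate}
\item We describe $k$ through the order of a pole, but give no unconditional
algorithm for it. The difficulty is to test whether two real zeros of exponential
polynomials coincide. The description is first-order over the real exponential
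field, so $k$ is computable if Schanuel's conjecture holds~\cite{MacW}. Can this
assumption be removed?
\item Our approximation of $\sigma$ examines all policies. Can it be done in
polynomial time?
\item What happens when the edge groups are free abelian of higher rank?
\end{enumerate}

\end{document}
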